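\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Ent}{\mathrm{H}}
\newcommand{\F}{\mathcal{F}}

\title{Tight Lower Bounds on Monotone Circuits\\ for Boolean Convolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the monotone circuit complexity of Boolean convolution, the operator with outputs $\bigvee_{i+j=k}(x_i\wedge y_j)$ for $0\le i,j<n$.
We show that every monotone circuit for it has at least $n^2/18$ AND gates.
Its monotone complexity is therefore $\Theta(n^2)$, which answers a question going back to the 1970s.
We also show that the least possible number of OR gates is $\Theta(n^2/\log\log n)$.
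The best previous lower bounds known to us are $\Omega(n^{4/3})$ for AND gates and $\Omega(n^2/\log^6 n)$ for OR gates.
Both of our lower bounds follow from theorems that apply to every system of edge-disjoint matchings, and in particular to every semi-disjoint bilinear form.
\end{abstract}

\section{Introduction}
This paper gives tight lower bounds for \emph{monotone circuits} that compute \emph{Boolean convolution}.
A monotone circuit is built from AND and OR gates of fan-in two.
The Boolean convolution of order $n$ has the inputs $x_0,\ldots,x_{n-1},y_0,\ldots,y_{n-1}$ and the outputs
\[
f_k=\bigvee_{i+j=k}(x_i\wedge y_j),\qquad k=0,\ldots,2n-2 .
\]
We treat it as a special case of a \emph{matching system}.
This is a sequence $M_1,\ldots,M_q$ of non-empty matchings on a common set $V$ of variables, with no edge in two of the matchings.
A circuit computes the system if for every $k$ one of its gates computes $f_k=\bigvee_{uv\in M_k}(u\wedge v)$.
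When all edges go between $x$-variables and $y$-variables, such a system is known as a semi-disjoint bilinear form~\cite{Wegener}.

Convolution is interesting here because fast integer multiplication computes it with nearly linear size when negations are allowed.
Without negations, the definition gives a circuit with $n^2$ AND gates and $(n-1)^2$ OR gates, and quadratic size has long been believed to be necessary~\cite{Lingas,Wegener}.
Monotone lower bounds also apply to pure dynamic programming algorithms for $(\min,+)$-convolution, even to those that only approximate the answer.

\subsection{Our Results}
We bound the two types of gates separately, each time allowing any number of gates of the other type.
The lower bounds make no assumption on the matching system beyond its definition.

\paragraph*{Matching Systems and AND Gates}
We first show that a constant fraction of the obvious AND gates can never be saved.

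\begin{theorem}\label{the:and}
Every monotone circuit that computes a matching system with $m$ edges has at least $m/18$ AND gates.
\end{theorem}

One AND gate per edge suffices, so Theorem~\ref{the:and} is optimal up to the constant for every system.

\begin{corollary}\label{cor:conv}
The monotone circuit complexity of the Boolean convolution of order $n$ is $\Theta(n^2)$.
The same holds for the convolution $f_c=\bigvee_{ab=c}(x_a\wedge y_b)$ over any group of order $n$.
\end{corollary}
\begin{proof}
In both cases the terms of each output form a matching, and each of the $n^2$ pairs of an $x$-variable and a $y$-variable occurs in exactly one output.
\end{proof}

The next corollary uses the standard passage from tropical to Boolean circuits~\cite{JuknaSeiwert}.

\begin{corollary}\label{cor:dp}
Suppose that a $(\min,+)$-circuit with non-negative constants approximates all of the values $\min_{i+j=k}(a_i+b_j)$ within some finite factor, for all non-negative inputs.
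Then it has at least $n^2/18$ addition gates.
\end{corollary}
\begin{proof}
An output of the circuit is zero exactly when the true value is zero.
Reading ``is zero'' as true turns $\min$ into OR and $+$ into AND, and so gives a monotone circuit for Boolean convolution.
\end{proof}

\paragraph*{Matching Systems and OR Gates}
For OR gates we obtain a slightly smaller bound.

\begin{theorem}\label{the:or}
There is a constant $c>0$ such that every monotone circuit that computes a system of $q$ matchings with $m\ge4$ edges in total has at least $cm/\log\log m-q$ OR gates.
\end{theorem}

The loss of $\log\log m$ is necessary, and it is necessary for convolution itself.

\begin{theorem}\label{the:upper}
The Boolean convolution of order $n$ has a monotone circuit with $O(n^2/\log\log n)$ OR gates.
\end{theorem}

Taking $m=n^2$ and $q=2n-1$ in Theorem~\ref{the:or} gives the following.

\begin{corollary}
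The least number of OR gates in a monotone circuit for the Boolean convolution of order $n$ is $\Theta(n^2/\log\log n)$.
\end{corollary}

Convolution thus differs from Boolean matrix product, for which the obvious circuit minimizes the numbers of both types of gates~\cite{MehlhornGalil,Paterson75}.

\subsection{Techniques}
Our plan resembles that of Korhonen's lower bounds on dynamic programming for maximum weight independent set~\cite{Korhonen}.
He extracts a vertex set from each gate, observes that the gate is useless for independent sets that hit this vertex set, and finds such an independent set by the probabilistic method.

In our setting the inputs on which $f_k$ is false are the independent sets of $M_k$.
From each gate we extract a graph, consisting of the edges of the whole system that the gate accepts.
An independent set of $M_k$ that contains an edge of this graph makes the gate true, and the gate is then of no help in showing that $f_k$ is false.
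A random independent set of $M_k$ easily contains edges of the \emph{other} matchings.
So a gate that accepts edges from many matchings is rarely useful for any of them.

Korhonen hits all of the extracted sets at once by the Lov\'asz Local Lemma.
We cannot do this, since many of our graphs may be small.
Instead we compare the random independent sets of all the matchings with a single random vertex set.
This shows that each gate is useful for $O(1)$ outputs in expectation, without the logarithmic factors that a union bound over the gates would cost.
Gate elimination then shows that the output $f_k$ needs $\Omega(|M_k|)$ useful AND gates.

OR gates can be shared between outputs, because a disjunction of variables accepts edges from many matchings.
We limit this sharing by an entropy argument: revealing a random endpoint of an edge roughly halves the uncertainty about which group of edges it came from.
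About $\log\log m$ halvings remove nearly all of the uncertainty.
The circuit of Theorem~\ref{the:upper} shows that this many are needed.

\subsection{Related Work}
Pippenger and Valiant~\cite{PippengerValiant} and Lamagna~\cite{Lamagna} proved $\Omega(n\log n)$ lower bounds for monotone convolution.
Blum~\cite{Blum} showed that $\Omega(n^{4/3})$ AND gates are needed, and Wei\ss~\cite{Weiss} showed that $\Omega(n^{3/2})$ OR gates are needed.
The closest earlier result is the $\Omega(n^2/\log^6n)$ bound on OR gates of Grinchuk and Sergeev~\cite{GrinchukSergeev}, obtained from circulant matrices without large all-one submatrices.
Lingas~\cite{Lingas} proved lower bounds for semi-disjoint bilinear forms in circuits with restricted AND-depth.

A 2017 preprint of Paterson~\cite{Paterson17} announced that convolution needs exactly $n^2$ AND gates.
As far as we know this claim was withdrawn, and later work treats the problem as open~\cite{Lingas}.
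We do not use it, and it would not imply Theorems~\ref{the:and}, \ref{the:or}, or~\ref{the:upper}.

Exact bounds for Boolean matrix product were obtained by Paterson~\cite{Paterson75} and by Mehlhorn and Galil~\cite{MehlhornGalil}.
Their replacement rules set to true a gate that accepts too much.
Our use of random independent sets can be seen as a probabilistic version of such a rule.
Discarding gates that are almost always true on random negative inputs is also a part of Razborov's method of approximations~\cite{AlonBoppana,Razborov}.

Two further ingredients are standard.
Lemma~\ref{lem:elim} adapts gate elimination, which has been used to count AND gates for a single quadratic function (see e.g.~\cite{LenzWegener}).
Lemma~\ref{lem:cover} follows a path in the circuit as in the game of Karchmer and Wigderson~\cite{KarchmerWigderson}.
Our upper bound is similar in spirit to the digit constructions used for arithmetic projection problems (see e.g.~\cite{KatzTao}).

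\subsection{Organization}
Section~\ref{sec:preli} fixes the notation and proves a lemma on hitting edge sets with random independent sets.
Section~\ref{sec:and} proves Theorem~\ref{the:and} and Section~\ref{sec:or} proves Theorem~\ref{the:or}.
The construction for Theorem~\ref{the:upper} is in Section~\ref{sec:opt}, and Section~\ref{sec:disc} lists what remains open.

\section{Preliminaries}\label{sec:preli}

\subsection{Graphs}
An edge is a two-element subset of $V$, and we identify a graph with its set of edges.
A vertex set is independent in a graph if it contains no edge of the graph.
We write $I+u$ for $I\cup\{u\}$.
The maximum size of a matching in $G$ is denoted by $\nu(G)$.
The $2\nu(G)$ endpoints of a maximum matching meet every edge of $G$.

A \emph{transversal} of a matching consists of one endpoint of each of its edges.
A \emph{partial transversal} is a subset of a transversal.

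\subsection{Monotone Circuits}
We regard the variables as gates of fan-in zero, and we fix a topological order of the gates.
Our outputs are not constant, so constants can be removed from a circuit without adding gates, and we assume that there are none.
An input is identified with its set of true variables.
Thus $g(I)$ is the value of the gate $g$ on $I\subseteq V$, and $f_k(I)=0$ if and only if $I$ is independent in $M_k$.

Throughout, $M_1,\ldots,M_q$ is a matching system with $m$ edges.

\begin{definition}
The \emph{accepted graph} of a gate $g$ is
$A_g=\{e\in M_1\cup\cdots\cup M_q : g(e)=1\}$.
The \emph{owner} $o(g)$ of $g$ is the least index $k$ that maximizes $|A_g\cap M_k|$.
\end{definition}

By monotonicity, if $g(I)=0$ then $I$ is independent in $A_g$.

\subsection{Entropy}
Logarithms are in base two.
The entropy of a random variable $X$ with finite range is $\Ent(X)=\sum_x\Pr[X=x]\log(1/\Pr[X=x])$.
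We use that $\Ent(X,Y)\le\Ent(X)+\Ent(Y)$, and that $\Ent(X)\ge\log(1/p)$ if no value of $X$ has probability more than $p$.

\subsection{Hitting Edge Sets with Independent Sets}
\begin{definition}
Let $M$ be a matching on $V$ and $0<\alpha\le1/2$.
The \emph{$\alpha$-sample} of $M$ is the following random independent set $I$ of $M$.
Every vertex not covered by $M$ is in $I$.
Independently for each edge $uv\in M$, we put $u$ into $I$ with probability $\alpha$, we put $v$ into $I$ with probability $\alpha$, and otherwise we put neither.
In the last case the edge is \emph{open}.
\end{definition}

An \emph{$\alpha$-random set} contains each vertex independently with probability $\alpha$.
The next lemma says that being independent in $M$ is no disadvantage for containing edges outside of $M$.

\begin{lemma}\label{lem:hitting}
Let $M$ be a matching on $V$, and let $\F$ be a family of one- and two-element subsets of $V$ with $\F\cap M=\emptyset$.
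If $I$ is the $\alpha$-sample of $M$ and $R$ is an $\alpha$-random set, then
\[
\Pr[I\text{ contains no member of }\F]\le\Pr[R\text{ contains no member of }\F].
\]
\end{lemma}
\begin{proof}
We change the distribution of $R$ into that of $I$ in steps, none of which decreases the probability of containing a member.
First we add all vertices not covered by $M$.
Then we change the distribution on the edges of $M$, one edge at a time.

Consider the step for an edge $uv$, and condition on the set $J$ chosen outside of $\{u,v\}$.
If $J$ contains a member there is nothing to show.
Otherwise, let $U$ consist of those $w\in\{u,v\}$ for which $J+w$ contains a member.
No member contains both $u$ and $v$, so the final set contains a member exactly when it meets $U$.
This has probability at most $\alpha|U|$ before the step and exactly $\alpha|U|$ after it.
\end{proof}

\section{Matching Systems and AND Gates}\label{sec:and}
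This section proves Theorem~\ref{the:and}.
We fix a monotone circuit that computes the system.
The following definition says what it means for a gate to be useful.

\begin{definition}
A gate $g$ \emph{separates} an edge $e=uv$ from a set $I\subseteq V\setminus e$ if $g(e)=1$ and $g(I+u)=g(I+v)=0$.
\end{definition}

A gate that separates $e$ from $I$ also separates $e$ from every subset of $I$.
We first show that each output needs many useful AND gates.

\begin{lemma}\label{lem:elim}
Let $I$ be an independent set of $M_k$, and let $e_1,\ldots,e_t$ be distinct edges of $M_k$ that are disjoint from $I$.
Then there are distinct AND gates $g_1,\ldots,g_t$ such that $g_j$ separates $e_j$ from $I$.
\end{lemma}
\begin{proof}
Write $e_j=u_jv_j$ and $I_j=I\cup\{u_1,\ldots,u_{j-1}\}$.
The sets $I_j+u_j$ and $I_j+v_j$ are independent in $M_k$, so the gate computing $f_k$ separates $e_j$ from $I_j$.
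Let $g_j$ be the first gate that separates $e_j$ from $I_j$.
It also separates $e_j$ from $I$.

The gate $g_j$ is not a variable, because the only variables true on $e_j$ are $u_j$ and $v_j$.
It is not an OR gate, because an input of it that is true on $e_j$ would be an earlier separating gate.
So $g_j$ is an AND gate.
Both of its inputs are true on $e_j$ and neither separates $e_j$ from $I_j$, so each is true on $I_j+u_j$ or on $I_j+v_j$.
As $g_j$ is false on both sets, one input is true only on $I_j+u_j$ and the other only on $I_j+v_j$.

It follows that both inputs of $g_j$ are false on $I_j$, while one of them is true on $I_j+u_j$.
For $j'>j$ we have $I_j+u_j\subseteq I_{j'}$.
Hence $g_j$ has an input that is true on $I_{j'}$ and $g_{j'}$ does not, so $g_j\ne g_{j'}$.
\end{proof}

The next lemma is the main step.
It shows that a gate is useful for only a constant number of outputs in expectation.

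\begin{lemma}\label{lem:share}
Let $g$ be a gate and $0<\alpha<1/2$.
For each $k$, let $I_k$ be the $\alpha$-sample of $M_k$, and let $p_k$ be the probability that $g$ separates some open edge of $M_k$ from $I_k$.
Then
\[
\sum_{k=1}^q p_k\le 1+\frac{0.37\,(1-2\alpha)}{\alpha^4}.
\]
\end{lemma}
\begin{proof}
For the owner of $g$ we use $p_{o(g)}\le1$.
Let $R$ be an $\alpha$-random set.
For $k\neq o(g)$ and $e\in A_g\cap M_k$, let $\mathcal{E}_{k,e}$ be the event that $e\subseteq R$ and that $R$ contains no edge of $A_g\setminus M_k$.

Suppose that $e=uv$ is open and $g$ separates it from $I_k$.
Then $I_k+u$ and $I_k+v$ are independent in $A_g$.
Every edge other than $e$ inside $I_k\cup e$ lies inside one of these two sets.
Hence $I_k$ contains no member of the family $\F=\{e'\setminus e : e'\in A_g\setminus M_k\}$.
Conditioned on $e$ being open, $I_k$ is the $\alpha$-sample of the matching $M_k\setminus\{e\}$ on $V\setminus e$, and Lemma~\ref{lem:hitting} applies to $\F$.
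We get
\begin{align*}
\Pr[e\text{ is open and }g\text{ separates it from }I_k]
&\le(1-2\alpha)\Pr[R\text{ contains no member of }\F]\\
&=\frac{1-2\alpha}{\alpha^2}\Pr[\mathcal{E}_{k,e}].
\end{align*}

Only edges of $A_g$ can be separated by $g$, so it remains to bound the expected number of the events $\mathcal{E}_{k,e}$ that hold.
Let $h=|A_g\cap M_{o(g)}|$.
If $\mathcal{E}_{k,e}$ holds, then $R$ contains an edge of $A_g$, and all edges of $A_g$ inside $R$ belong to $M_k$.
The matchings share no edges, so this happens for at most one $k$.
At most $|A_g\cap M_k|\le h$ of the events therefore hold at the same time.
Moreover, none of them holds if $R$ contains one of the $h$ disjoint edges of $A_g\cap M_{o(g)}$.
Consequently
\[
\sum_{k\ne o(g)}\ \sum_{e\in A_g\cap M_k}\Pr[\mathcal{E}_{k,e}]\le h(1-\alpha^2)^h\le h\exp(-\alpha^2h)\le\frac{0.37}{\alpha^2},
\]
where the last step uses $z\exp(-z)\le0.37$.
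The lemma follows by a union bound over the edges $e$.
\end{proof}

\subsection{Proof of Theorem~\ref{the:and}}
Let $N$ be the number of AND gates and let $\alpha=3/7$, so that each edge is open with probability $1/7$.
By Lemma~\ref{lem:elim}, the number of open edges of $M_k$ is at most the number of AND gates that separate some open edge of $M_k$ from $I_k$.
We take expectations, sum over $k$, and apply Lemma~\ref{lem:share} to each AND gate.
This gives
\[
\frac m7\le N\Bigl(1+\frac{0.37}{7}\Bigl(\frac73\Bigr)^4\Bigr)\le\frac{18N}{7}.
\]
Hence $N\ge m/18$.\qed

\section{Matching Systems and OR Gates}\label{sec:or}
This section proves Theorem~\ref{the:or}.
We fix a monotone circuit with $N$ OR gates that computes the system.
From now on $I_k$ denotes the $1/2$-sample of $M_k$, which contains exactly one endpoint of each edge of $M_k$.

The \emph{conjuncts} of a variable or an OR gate consist of just the gate itself.
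The conjuncts of an AND gate are the conjuncts of its two inputs.
So every gate computes the AND of its conjuncts.
A conjunct is \emph{foreign} to $k$ if it is a variable or an OR gate whose owner is not $k$.

\begin{definition}
A \emph{port} is a pair $\pi=(g,k)$, where $g$ is the gate designated to compute $f_k$ or an input of an OR gate with owner $k$.
Its edge set is $X_\pi=A_g\cap M_k$.
The port is \emph{active} if some conjunct of $g$ that is foreign to $k$ is false on $I_k$.
\end{definition}

There are at most $2N+q$ ports.
The next lemma shows that the active ones always cover the system.

\begin{lemma}\label{lem:cover}
For every outcome of $I_k$, each edge $e\in M_k$ belongs to $X_\pi$ for some active port $\pi$.
\end{lemma}
\begin{proof}
Among the ports $(g,k)$ with $g(e)=1$ and $g(I_k)=0$, take one whose gate comes first.
Such a port exists, because the gate computing $f_k$ qualifies.
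Some conjunct $s$ of $g$ is false on $I_k$, and it is true on $e$.
If $s$ were an OR gate with owner $k$, then one of its inputs would be true on $e$ and false on $I_k$, giving an earlier port.
So $s$ is foreign to $k$.
\end{proof}

A foreign gate that accepts a large matching is rarely false.

\begin{lemma}\label{lem:foreign}
If $s$ is a gate and $k\ne o(s)$, then $\Pr[s(I_k)=0]\le(3/4)^{\nu(A_s)/2}$.
\end{lemma}
\begin{proof}
Let $h=|A_s\cap M_{o(s)}|$.
The graph $A_s\setminus M_k$ contains the matching $A_s\cap M_{o(s)}$ of size $h$.
As $|A_s\cap M_k|\le h$, it also contains a matching of size at least $\nu(A_s)-h$.
One of these two matchings has at least $\nu(A_s)/2$ edges.
If $s(I_k)=0$ then $I_k$ contains none of its edges, and the bound follows from Lemma~\ref{lem:hitting}.
\end{proof}

Lemma~\ref{lem:foreign} and a union bound will deal with ports that have more than about $\log m$ edges.
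For smaller ports we need the following lemma.

\begin{lemma}\label{lem:halving}
Let $(Y_\pi)_{\pi\in\Pi}$ be a non-empty family of matchings with $\ell\ge1$ edges each, such that every edge belongs to $Y_\pi$ for at most $\Lambda$ indices $\pi$.
For a vertex set $C$, let $d(C)$ be the number of indices $\pi$ such that $C$ is a partial transversal of $Y_\pi$.
If $\pi$ is uniformly random and $C$ is a uniformly random transversal of $Y_\pi$, then
\[
\Pr\bigl[d(C)\ge(2\ell\Lambda)^2\bigr]\le(3/4)^\ell\log|\Pi| .
\]
\end{lemma}
\begin{proof}
Let $\theta=(2\ell\Lambda)^2$.
We generate $C$ one vertex at a time, starting from $C_0=\emptyset$.
To get $C_{j+1}$, we add to $C_j$ a uniformly random endpoint $u$ of a uniformly random edge $uv\in Y_\pi$ disjoint from $C_j$.
Then $C_\ell$ is a uniformly random transversal, and $d(C_{j+1})\le d(C_j)$.

Condition on $C_0,\ldots,C_j$, where $j<\ell$, and let $D=d(C_j)$.
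This sequence is equally likely under each of the $D$ indices counted by $d(C_j)$.
So $(\pi,u)$ is uniformly distributed over $Q=2(\ell-j)D$ pairs, and $\Pr[u=w]=d(C_j+w)/Q$ for every $w\notin C_j$.
The vertex $v$ has the same distribution as $u$.
Therefore
\[
\Ent(u)=\Ent(v)=\log Q-\Ex[\log d(C_{j+1})].
\]
Each value of the ordered pair $(u,v)$ has probability at most $\Lambda/Q$, so $\Ent(u,v)\ge\log(Q/\Lambda)$.
Now $\Ent(u,v)\le\Ent(u)+\Ent(v)$ gives
\[
\Ex[\log d(C_{j+1})]\le\tfrac12\log(Q\Lambda)\le\tfrac12\log D+\tfrac14\log\theta .
\]
When $D\ge\theta$, this is at most $\frac34\log D$.

Define $\Phi_j=\log d(C_j)$ if $d(C_j)\ge\theta$, and $\Phi_j=0$ otherwise.
Once $\Phi_j$ is zero it stays zero.
Hence, without the conditioning, $\Ex[\Phi_{j+1}]\le\frac34\Ex[\Phi_j]$.
We have $\Phi_0\le\log|\Pi|$, and $\Phi_\ell\ge1$ whenever $d(C_\ell)\ge\theta$.
Markov's inequality completes the proof.
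\end{proof}

\subsection{Proof of Theorem~\ref{the:or}}
By choosing $c$ small we may assume that $m$ is large and that $N\le m$.
As $q\le m$, there are at most $3m$ ports.
We set
\[
L=\log m,\qquad T=15L,\qquad \Lambda=12T,\qquad \ell=\lceil8\log L\rceil,\qquad \theta=(2\ell\Lambda)^2 .
\]
Note that $\theta=O(L^3)$, $(3/4)^\ell\le L^{-3}$, $2^{-\ell}\le L^{-8}$, and $(3/4)^{T/2}\le m^{-3}$.

A port $\pi$ is \emph{large} if $|X_\pi|>T$.
An edge is \emph{crowded} if it belongs to $X_\pi$ for more than $\Lambda$ ports $\pi$ that are not large.
There are at most $3mT/\Lambda=m/4$ crowded edges.
A port that is not large is \emph{medium} if $X_\pi$ has at least $100\ell$ uncrowded edges, and \emph{small} otherwise.
None of these notions depends on the samples $I_k$.
We will show that active large and medium ports cover only $o(m)$ edges in expectation.

If $s$ is a conjunct of $g$ and $\pi=(g,k)$ is a port, then $X_\pi\subseteq A_s$ and so $\nu(A_s)\ge|X_\pi|$.
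A variable accepts at most one edge of $M_k$.
Hence all conjuncts of large and medium ports are OR gates.

By Lemma~\ref{lem:foreign} and a union bound over the conjuncts, a large port is active with probability at most $N(3/4)^{T/2}\le m^{-2}$.
The expected number of edges covered by active large ports is thus at most $3m\cdot m^{-2}\cdot m=3$.

\begin{lemma}\label{lem:medium}
The expected number of active medium ports is $O(m/L^2)$.
\end{lemma}
\begin{proof}
For each medium port $\pi=(g,k)$, fix a set $Y_\pi\subseteq X_\pi$ of $\ell$ uncrowded edges.
Every edge belongs to $Y_\pi$ for at most $\Lambda$ medium ports.
Let $C_\pi$ be the set of endpoints of edges of $Y_\pi$ that are not in $I_k$.
It is a uniformly random transversal of $Y_\pi$.
Call a vertex set \emph{popular} if it is a transversal of $Y_\pi$ for at least $\theta$ medium ports $\pi$.
By Lemma~\ref{lem:halving}, the expected number of medium ports for which $C_\pi$ is popular is at most
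\[
3m\,(3/4)^\ell\log(3m)=O(m/L^2).
\]

Every other active medium port $\pi=(g,k)$ is \emph{activated} by some OR gate $s$.
By this we mean that $s$ is a conjunct of $g$, that $k\ne o(s)$ and $s(I_k)=0$, and that $C_\pi$ is not popular.
As $N\le m$, it suffices to show that a fixed OR gate $s$ activates $O(L^{-5})$ medium ports in expectation.

Let $\nu=\nu(A_s)$.
We only need to consider medium ports $\pi=(g,k)$ such that $s$ is a conjunct of $g$ and $k\ne o(s)$.
For these $Y_\pi\subseteq A_s$, and if there are any then $\nu\ge100\ell$.
Let $W$ be a set of $2\nu$ vertices that meets every edge of $A_s$.
We distinguish two kinds of activations.

The first kind has $C_\pi\subseteq W$.
Then $Y_\pi$ has a transversal inside $W$ that is not popular, and at most $\theta\binom{2\nu}{\ell}$ ports have such a transversal.
By Lemma~\ref{lem:foreign}, the expected number of these activations is at most
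\begin{equation}\label{eq:first}
\theta\binom{2\nu}{\ell}(3/4)^{\nu/2}.
\end{equation}

The second kind has $C_\pi\not\subseteq W$.
Then some edge $uv\in Y_\pi$ has $v\in C_\pi\setminus W$, and so $u\in W\cap I_k$.
Fix $u\in W$ and let $\delta$ be its degree in $A_s$.
At most $\delta\Lambda$ of the ports under consideration have an edge of $Y_\pi$ incident to $u$.
If $u\in I_k$ and $s(I_k)=0$, then $I_k$ contains none of the $\delta$ neighbors of $u$ in $A_s$.
By Lemma~\ref{lem:hitting}, applied to singletons, and by Lemma~\ref{lem:foreign},
\[
\Pr[u\in I_k\text{ and }s(I_k)=0]\le\min\bigl(2^{-\delta},(3/4)^{\nu/2}\bigr)\le2^{-\delta/2}(3/4)^{\nu/4}.
\]
We sum over these ports and over $u\in W$, using $\delta2^{-\delta/2}\le2$.
The expected number of activations of the second kind is at most
\begin{equation}\label{eq:second}
4\Lambda\,\nu\,(3/4)^{\nu/4}.
\end{equation}

Finally, write $\nu=z\ell$ with $z\ge100$.
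Then $\binom{2\nu}{\ell}\le(6z)^\ell$ and $\nu\le(2z)^\ell$, while both $6z(3/4)^{z/2}$ and $2z(3/4)^{z/4}$ are at most $1/2$.
The sum of \eqref{eq:first} and \eqref{eq:second} is therefore at most $(\theta+4\Lambda)2^{-\ell}=O(L^{-5})$.
\end{proof}

A medium port has at most $T$ edges, so by Lemma~\ref{lem:medium} the active medium ports cover $O(m/L)$ edges in expectation.
The small ports together cover at most $100\ell(2N+q)$ uncrowded edges.
By Lemma~\ref{lem:cover}, the active ports always cover all uncrowded edges, of which there are at least $3m/4$.
Taking expectations gives
\[
3m/4\le100\ell(2N+q)+3+O(m/L).
\]
For large $m$ this implies $2N+q\ge m/(200\ell)$.
As $\ell=O(\log\log m)$, the theorem follows.\qed

\section{Optimality of Theorem~\ref{the:or}}\label{sec:opt}
We now prove Theorem~\ref{the:upper}.
We split the terms of each output into groups of $r$ terms and write each group in conjunctive normal form.
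The groups are chosen so that every clause ignores one digit of the output index, which lets many outputs share it.

Assume that $n$ is large, and let
\[
r=\lfloor\tfrac12\log\log n\rfloor,\qquad B=4^r,\qquad K=B^{2^r},\qquad w=\lceil n/r\rceil .
\]
We have $\log K=2r2^r=o(\log n)$, so $K\le w\le n$, and also $rw\le2n$.
We interpret $x_i$ and $y_i$ as the constant $0$ when $i\notin\{0,\ldots,n-1\}$.

Label the $2^r$ lowest digit positions of base-$B$ notation with the $2^r$ subsets of $P=\{0,\ldots,r-1\}$.
For an integer $k\ge0$ and $S\subseteq P$, let $k_S$ be the digit of $k$ in position $S$ multiplied by its place value.
For $a\in P$ define
\[
\phi_a(k)=\sum_{S\ni a}k_S ,
\]
so that $0\le\phi_a(k)<K$.
For an integer $b$ with $-K<b<w$, define
\[
i_a(k,b)=aw+b+\phi_a(k),\qquad j_a(k,b)=k-i_a(k,b).
\]

Every index $i\in\{0,\ldots,n-1\}$ can be written as $aw+t$ with $a\in P$ and $0\le t<w$.
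It then equals $i_a(k,b)$ for $b=t-\phi_a(k)$.
Using this and distributivity,
\begin{equation}\label{eq:cnf}
f_k=\bigvee_b\ \bigvee_{a\in P}\bigl(x_{i_a(k,b)}\wedge y_{j_a(k,b)}\bigr)=\bigvee_b\ \bigwedge_{S\subseteq P}Z(k,b,S),
\end{equation}
where
\[
Z(k,b,S)=\bigvee_{a\notin S}x_{i_a(k,b)}\ \vee\ \bigvee_{a\in S}y_{j_a(k,b)} .
\]

\begin{lemma}
The clauses $Z(k,b,S)$ and $Z(k-k_S,b,S)$ are the same.
\end{lemma}
\begin{proof}
Replacing $k$ by $k-k_S$ sets the digit in position $S$ to zero and keeps the other digits.
If $a\notin S$, then $\phi_a(k)$ does not change, so neither does $i_a(k,b)$.
If $a\in S$, then $k$ and $\phi_a(k)$ both decrease by $k_S$, so $j_a(k,b)$ does not change.
\end{proof}

For each $b$ and $S$ it therefore suffices to build the clauses with $k_S=0$ and $0\le k<2n$.
There are at most $(2n+K)/B\le3n/B$ such values of $k$, and at most $2w$ values of $b$.
Each clause takes fewer than $r$ OR gates, so all clauses together take at most
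\[
r\cdot2w\cdot2^r\cdot\frac{3n}{B}\le\frac{12n^2}{2^r}
\]
OR gates.
The outer disjunctions in \eqref{eq:cnf} take at most $2n\cdot2w\le8n^2/r$ more.
The total is $O(n^2/\log\log n)$, which proves Theorem~\ref{the:upper}.\qed

\section{Conclusions and Future Work}\label{sec:disc}
We determined, up to constant factors, the total number of gates, the number of AND gates, and the number of OR gates that a monotone circuit needs for Boolean convolution.
The lower bounds use only that the outputs are edge-disjoint matchings.

We have not determined the exact number of AND gates, which we only place between $n^2/18$ and $n^2$.
The constant $18$ is not optimized, but our argument cannot reach $1$ as it stands.
Only open edges are charged to gates, while the other edges are spent on hitting the accepted graphs.

The circuit of Section~\ref{sec:opt} saves OR gates at the price of about $n^22^r/r$ AND gates.
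It would be interesting to know whether $o(n^2)$ OR gates and $O(n^2)$ AND gates can be achieved in the same circuit.

Finally, Lemma~\ref{lem:share} relies on having many outputs, since it uses that the edges of one matching occur in the negative inputs of another.
It does not apply to a function with a single output such as triangle detection, for which the lower bound of Alon and Boppana~\cite{AlonBoppana} is a polylogarithmic factor below $n^3$.
Removing that factor seems to need a new way of limiting how often a gate is reused.

\end{document}
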